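\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title[Finitarily Bernoulli fields of infinite range]{The Uniform Spanning Forest and Other Infinite-Range Fields are Finitarily Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two stationary random fields on $\z^d$ are {\em finitarily isomorphic} if some measurable isomorphism between them becomes a homeomorphism when null sets are discarded. By an example of Gabor, a finitary factor of an i.i.d.\ field need not be finitarily isomorphic to an i.i.d.\ field. The known finitary codings of lattice models therefore do not give isomorphisms, and Meyerovitch and Spinka asked for natural additional conditions that would.

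We show that it is enough for the factor to have an independent complement and one local modification whose odds depend summably on the other sites. No Markov property or rate of mixing is needed. It follows that the uniform spanning forest of $\z^d$ is finitarily isomorphic to an i.i.d.\ field. So are the random-cluster model with any real $q\ge1$ and the ferromagnetic Ising model with any summable couplings, whenever their infinite-volume measures are unique.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the isomorphism problem for random fields in the nearly continuous, or finitary, category. A {\em field} is a random element $X=(X_v)_{v\in\z^d}$ of $K^{\z^d}$ with a translation invariant law, where $K$ is compact and metrizable. It is {\em finite} if $K$ is finite. A factor map is {\em finitary} if its restriction to some set of full measure is continuous, and a {\em finitary isomorphism} is an isomorphism that is finitary in both directions. A finite field is {\em finitarily Bernoulli} if it is finitarily isomorphic to a finite i.i.d.\ field.

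Keane and Smorodinsky proved that entropy classifies finite i.i.d.\ processes on $\z$, and also finite mixing Markov chains, up to finitary isomorphism \cite{KS1,KS2}. Rudolph characterized the finitarily Bernoulli processes on $\z$ \cite{Ru}, and Smorodinsky showed that they include the finitely dependent ones \cite{Sm}. It was conjectured that, as in Ornstein's theory, they include every finitary factor of an i.i.d.\ process. Gabor disproved this \cite{Ga}. Meyerovitch and Spinka then showed that such a factor becomes finitarily Bernoulli when it is joined with a suitable process of small entropy. They asked which natural additional conditions make the factor itself finitarily Bernoulli \cite[Section 8]{MS}.

Many models of statistical mechanics are known to be finitary factors of i.i.d.\ fields. Van den Berg and Steif proved this for the nearest neighbor Ising model in its uniqueness regime \cite{BS}. Harel and Spinka extended their result to monotone models of infinite range, including the random-cluster and long-range Ising models \cite{HS}; see \cite{Fa} for recent bounds on the coding radius. Ray and Spinka treated the gradient of the Potts model \cite{RS}, and Tim\'ar the uniform spanning forest \cite{Ti}. None of these codings is shown to be invertible. The methods of \cite{KS1,KS2,Sm} rely on markers that cut a process into independent pieces, and infinite-range interactions do not provide such markers.

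A different way to build nearly continuous equivalences is the method of templates. It was introduced by Roychowdhury and Rudolph \cite{RR} and developed by Dykstra and \c Sahin \cite{DS} to compare the Morse system with the binary odometer. One works back and forth between two systems without choosing a map at any finite stage. Instead one carries a whole family of maps, and commits only to their values on a {\em good set} where they all agree. We apply this idea in positive entropy, with the family of maps indexed by auxiliary randomness.

A {\em noise} is an i.i.d.\ field of uniform variables on $[0,1]$. We write $X\times X'$ for a pair of independent fields.

\begin{definition}\label{switch}
A finite field $X$ has a {\em switch} if there are a finite set $\Delta\subset\z^d$ and distinct patterns $a,b$ on $\Delta$, of positive probability, such that
\[\PP(X_\Delta=b\mid X_{\Delta^c})=e^{\Psi(X_{\Delta^c})}\,\PP(X_\Delta=a\mid X_{\Delta^c})\quad\text{a.s.}\]
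Here $\Psi$ is a real function with $|\Psi(x)-\Psi(x')|\le\sum_{u:\,x_u\ne x'_u}\theta_u$ for some summable family $\theta_u\ge0$.
\end{definition}

This is a local condition, unrelated to mixing. For instance, every stationary Gibbs measure of a summable pair interaction has a switch, at every temperature.

\begin{theorem}\label{main}
For a finite field $X$ with a switch, the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is finitarily Bernoulli.
\item[(ii)] If $V$ is a noise, then $X\times V$ is finitarily isomorphic to a noise.
\item[(iii)] For some field $X'$, the product $X\times X'$ is finitarily isomorphic to a noise.
\end{enumerate}
Any two such fields that satisfy these conditions and have equal entropy are finitarily isomorphic.
\end{theorem}

Thus the conjecture above is true for complemented factors with a switch. Condition (ii) involves no matching of entropies, and this makes it possible to verify.

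\begin{theorem}\label{models}
Each of the following fields is finitarily isomorphic to every finite i.i.d.\ field of the same entropy.
\begin{enumerate}
\item[(a)] The uniform spanning forest of $\z^d$, $d\ge2$.
\item[(b)] The random-cluster measure on $\z^d$, $d\ge2$, with $0<p<1$ and real $q\ge1$, if the free and wired measures coincide.
\item[(c)] The Ising model on $\z^d$, $d\ge1$, with summable translation invariant ferromagnetic couplings and any constant external field, if its Gibbs measure is unique.
\item[(d)] The gradient of the $q$-state Potts measure on $\z^d$, $d\ge2$, with constant boundary condition, if the associated free and wired random-cluster measures coincide and have an infinite cluster.
\end{enumerate}
\end{theorem}

The uniqueness hypotheses are sharp. When they fail, the free and wired measures, the plus state, and the Potts gradient are not even finitary factors of i.i.d.\ fields \cite{HS,RS}. Part (b) includes the critical planar model for $1\le q\le4$ \cite{DST}. Part (c) includes the critical chain with couplings $|u|^{-\alpha}$ for $1<\alpha<2$ \cite{ADS}. Part (d) includes the Ising contours at every positive temperature below the critical one \cite{Ra}.

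We obtain no bound on the coding radius, and we do not know whether the switch can be omitted from Theorem \ref{main}. Corollary \ref{stable} records what we can prove without it.

\section{Templates Indexed by Noise}

We first describe the construction informally. Suppose that a system $\Omega$ has nearly continuous coordinates $(A,V)$, where $A$ is a finite field and $V$ is an independent noise. Let $B$ be a finite finitary factor of $\Omega$. Each value of $V$ gives a map from configurations of $A$ to configurations of $B$, so the values of $V$ play the part of templates. The good set consists of those configurations of $A$ near which almost all of these maps write the same symbol at the origin.

\subsection{The Induction}

Under condition (ii), one system $\Omega$ has both the coordinates $(X,V)$ and i.i.d.\ coordinates. Inside $\Omega$ we build two increasing sequences of finite fields $(A_k)$ and $(B_k)$. Each $A_k$ is a copy of $X$ in which the states of a few switches are hidden. Each $B_k$ is a copy of an i.i.d.\ field $Y$ in which a few bits are hidden. In the diagram
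\[B_0\longleftarrow A_1\longleftarrow B_1\longleftarrow A_2\longleftarrow B_2\longleftarrow\cdots\]
every arrow is a family of maps with a good set of probability close to one.

To produce the next arrow, we reorder the templates so that a few leading digits of the noise carry the information that is still missing. We then store those digits in hidden switches, or in hidden bits. Nothing decided on a good set is ever revised, and so the limits of the two sequences are finitary functions of each other.

Several other ingredients are borrowed. The alternating entropy gaps go back to \cite{KS1}. Our reordering maps are a form of arithmetic coding, and the reuse of leftover random bits is in the spirit of \cite{HHPR}. Section \ref{sampling} applies Rosenblatt's transformation \cite{Ro} along a random order. In the examples we use monotone sandwiching as in \cite{PW,HS}, a bounding chain in the sense of \cite{Hu}, and a tree of clusters of the kind introduced in \cite{RS}.

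\subsection{The Organization of the Paper}

\begin{description}
\item[Section \ref{goodsets}] We define good sets and free extensions.
\item[Sections \ref{reordering} - \ref{sampling}] We develop two ways of changing the noise coordinates.
\item[Sections \ref{switches} - \ref{storing}] We locate non-overlapping switches in $X$ and show how to store bits in them.
\item[Section \ref{bernoulli}] We describe the i.i.d.\ field $Y$.
\item[Sections \ref{induction} - \ref{convergence}] We carry out the induction and prove Theorem \ref{main}.
\item[Section \ref{examples}] We prove Theorem \ref{models}.
\end{description}

\section{Good Sets and Free Extensions}\label{goodsets}

Fields that appear together are jointly stationary. We write $|v|$ for the maximum norm, $\Lambda_r=\{v:|v|\le r\}$, and $(\tau_vx)_u=x_{u+v}$. Logarithms are to base $2$, and $H(\delta)$ is the entropy of $(\delta,1-\delta)$. For finite fields, $h$ is the entropy per site and $h(Z\mid A)=h(Z,A)-h(A)$.

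A factor of a finite field $A$ is {\em $A$-local} if its value at the origin depends on a fixed finite set of coordinates of $A$. The same term applies to random subsets $R$ of $\z^d$, and $\rho(R)=\PP(0\in R)$ is the density of $R$.

\begin{definition}
Let $\xi$ and $X$ be random variables with values in compact metric spaces. Write $\xi\preceq X$ if $\xi=f(X)$ a.s., where the restriction of $f$ to some set of full measure is continuous. Write $X\approx X'$ if $X\preceq X'$ and $X'\preceq X$.

If $\xi$ takes finitely many values, the {\em good set of $\xi$ given $X$} is the union of all open sets $O$ such that $\xi$ is a.s.\ constant on $\{X\in O\}$. Let $\mathsf u(\xi\mid X)$ be the probability that $X$ is not in the good set.
\end{definition}

The relation $\preceq$ is transitive, and a countable tuple of variables $\preceq X$ is again $\preceq X$. For fields, joint stationarity makes $f$ equivariant almost everywhere. Thus $Z_0\preceq X$ implies $Z\preceq X$, and $X\approx X'$ gives a finitary isomorphism.

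\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $\xi$ takes finitely many values, then $\xi\preceq X$ if and only if $\mathsf u(\xi\mid X)=0$.
\item[(b)] If $X\preceq X'$, then $\mathsf u(\xi\mid X')\le \mathsf u(\xi\mid X)$.
\item[(c)] Suppose $0\le f_n\le p\le g_n\le1$, where $f_n,g_n\preceq X$ and $\EE(g_n-f_n)\to0$. Then $p\preceq X$.
\item[(d)] If $A$ and $Z$ are finite fields and $Z$ has $s$ symbols, then $h(Z\mid A)\le \mathsf u(Z_0\mid A)\log s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Countably many of the sets $O$ cover the good set. Two of them that meet inside the support of $X$ carry the same constant. This gives one direction of (a), and the other holds because a continuous function with finitely many values is locally constant. For (b), each event $\{X\in O\}$ agrees a.s.\ with an event $\{X'\in O'\}$ with $O'$ open. In (c), $p=\sup f_n=\inf g_n$ a.s., so $p$ is both lower and upper semicontinuous on a set of full measure. For (d), $h(Z\mid A)\le H(Z_0\mid A)$, and $A$ determines $Z_0$ on the good set.
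\end{proof}

The binary digits of a uniform variable are nearly continuous functions of it. By interleaving digits, a finite or countable family of independent noises is $\approx$ a single noise.

\begin{definition}
A field $\Omega$ is {\em free over} a field $A$ if $\Omega\approx(A,V)$ for a noise $V$ independent of $A$.

Let $A$ be finite, and let $m$ be an $A$-local field of nonnegative integers. An {\em $m$-string over $A$} is a field $\beta$ such that, given $A$, the words $\beta_v$ are independent and uniform on $\{0,1\}^{m_v}$.
\end{definition}

\begin{lemma}\label{absorb}
Suppose that the coordinates of a finite field $\xi$ are conditionally independent given $A$, and that their conditional laws are $\preceq A$. If $V$ is a noise independent of $(A,\xi)$, then $(A,\xi,V)$ is free over $A$.
\end{lemma}

\begin{proof}
At each site $v$, divide $[0,1]$ into intervals whose lengths are the conditional probabilities of the symbols. The new noise at $v$ is the point at relative position $V_v$ in the interval of $\xi_v$.
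\end{proof}

\section{Reordering Maps}\label{reordering}

We use the Rokhlin lemma and the Shannon--McMillan theorem for $\z^d$ \cite{KW}. The first gives, in an aperiodic field, a stationary family of disjoint translates of any given box that covers the origin with probability as close to one as desired. The second says that, for an ergodic finite field, the information per site of the pattern on a large cube converges in probability to the entropy.

\begin{lemma}\label{packing}
Let $A$ be a nonconstant mixing finite field, let $T=[0,n)^d\cap\z^d$, and let $L\ge1$. Let $F$ be a set depending on finitely many coordinates, with $\PP(A\in F)>1-\delta$. There are finitely many disjoint $A$-local sets $\mathcal T_j$, whose points we call corners, such that:
\begin{enumerate}
\item the tiles $g+T$, as $g$ ranges over all corners, are disjoint and cover the origin with probability greater than $1-2\delta$;
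\item $\tau_gA\in F$ for every corner $g$;
\item distinct corners in the same $\mathcal T_j$ are at distance at least $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\ell\ge L$ with $d/\ell<\delta/2$. The field $A$ is aperiodic, so there is a stationary family of disjoint translates of $[0,\ell n)^d$ that covers the origin with probability greater than $1-\delta/2$. We may take the family to be $A$-local: approximate its base by a finite union of cylinders, and discard any boxes that overlap.

For an offset $o\in T$, consider in each large box the translates of $T$ that it contains and whose corners have relative position congruent to $o$ modulo $n$. Keep those that satisfy (2). The average over $o$ of the probability that the origin is covered equals the probability that $A\in F$ and that $T$ lies in a large box. This exceeds $1-2\delta$, so some $o$ gives (1). Sorting the corners by their relative position in the large box gives (3).
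\end{proof}

\begin{proposition}\label{coding}
Let $\Omega$ be a mixing field that is free over a nonconstant finite field $A$. Let $Z\preceq\Omega$ be a finite field, and let $m$ be an $A$-local field of nonnegative integers with $\EE m_0>h(Z\mid A)$. For every $\varepsilon>0$ there is an $m$-string $\beta$ over $A$ such that $\Omega$ is free over $(A,\beta)$ and
\[\mathsf u(Z_0\mid A,\beta)<\varepsilon.\]
\end{proposition}

\begin{proof}
Write $\Omega\approx(A,V)$ and $h_0=h(Z\mid A)$. Fix $\gamma>0$ with $\EE m_0>h_0+4\gamma$, and a small $\delta>0$ with $H(\delta)<\gamma$.

By Lemma \ref{basic}(a) there is $r\ge\max m$ such that, with probability greater than $1-\delta$, the pattern of $A$ on $\Lambda_r$ and the first $r$ digits of $V$ on $\Lambda_r$ a.s.\ determine $Z_0$. Let $\hat Z_0$ be the determined value in that case, and a new symbol $*$ otherwise. This defines a finite field $\hat Z$. It is a function of $Z$ and the positions of the stars, so $h(\hat Z\mid A)<h_0+\gamma$.

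Let $T$ be a cube of side $n$. Apply the ergodic theorem to $m$, and the Shannon--McMillan theorem to $A$ and to $(A,\hat Z)$. For large $n$, the field $A$ has both of the following properties with probability greater than $1-\delta$:
\begin{itemize}
\item $\sum_{v\in T}m_v\ge(h_0+3\gamma)|T|$;
\item given $A_T$, some list of at most $2^{(h_0+2\gamma)|T|}$ patterns contains $\hat Z_T$ with conditional probability greater than $1-\delta$.
\end{itemize}
Take tiles with these properties from Lemma \ref{packing}.

Consider one tile, which we translate to $T$. Let $T^\circ=\{v:v+\Lambda_r\subset T\}$, and call $\hat Z_{T^\circ}$ the {\em message}. It is a function of $A_T$ and of the array formed by the first $r$ digits of $V$ on $T$. Hence its conditional law given $A$ depends only on $A_T$. Restricting the patterns in our list to $T^\circ$ gives a list of messages.

Order the $2^{r|T|}$ possible arrays, by a rule depending only on $A_T$, so that the arrays with any one message form a run of consecutive arrays. The {\em reordering map} replaces the array by its rank, written as a word of $r|T|$ bits. Put $\ell=\sum_{v\in T}m_v$. Distribute the first $\ell$ bits of the rank among the sites of $T$, giving $m_v$ bits to $v$. These are the words $\beta_v$. Give $r-m_v$ of the remaining bits to $v$, and append the unused digits of $V_v$ to form $V'_v$. At a site outside all tiles, let $\beta_v$ be the first $m_v$ digits of $V_v$, and let $V'_v$ be formed by the rest.

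Given $A$, we have only applied bijections to disjoint finite sets of fair bits. So $\beta$ is an $m$-string, $V'$ is a noise independent of $(A,\beta)$, and $(A,V)\approx(A,\beta,V')$.

The first $\ell$ bits place the rank in one of $2^\ell$ intervals of equal length. They determine the message if it is on the list and the interval contains neither end of its run. Given $A$, this fails with probability at most $\delta+2^{1-\gamma|T|}$. We must also allow for the origin lying in none of the sets $g+T^\circ$, and for $\hat Z_0=*$. Altogether,
\[\mathsf u(Z_0\mid A,\beta)\le4\delta+2dr/n+2^{1-\gamma|T|}.\]
This is less than $\varepsilon$ if $\delta$ is small and $n$ is large.
\end{proof}

\section{Sequential Sampling}\label{sampling}

Let $I$ be $\z^d$ or its set of edges. We regard a field on the edges as a field on $\z^d$ by attaching to each vertex its $d$ forward edges. Let $E$ be a finite field, and let $\zeta=(\zeta_i)_{i\in I}$ be a field with values in a finite ordered set. Let $t$ and $V$ be noises on $I$, independent of each other and of $(E,\zeta)$.

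Say that $j$ {\em precedes} $i$ if $t_j<t_i$. Let $\mathcal F_i$ be generated by $E$, $t$, and the values $\zeta_j$ for $j$ preceding $i$. Put
\[F_i(a)=\PP(\zeta_i\le a\mid\mathcal F_i),\qquad F_i(a-)=\PP(\zeta_i<a\mid\mathcal F_i),\]
\[U_i=(1-V_i)\,F_i(\zeta_i-)+V_i\,F_i(\zeta_i).\]
Almost surely, $\zeta_i$ is the unique symbol $a$ with $F_i(a-)<U_i<F_i(a)$.

\begin{lemma}\label{seq}
The variable $U_i$ is uniform given $\mathcal F_i$ and the preceding $U_j$. In particular, $U$ is a noise independent of $(E,t)$. If
\[\text{\rm(S1)}\quad F_i\preceq(E,\zeta,t)\qquad\text{and}\qquad\text{\rm(S2)}\quad\zeta_i\preceq(E,t,U)\]
for every $i$, then $(E,\zeta,t,V)\approx(E,t,U)$.
\end{lemma}

\begin{proof}
Condition on $\mathcal F_i$ and on the preceding $V_j$. This determines the preceding $U_j$. The conditional distribution function of $\zeta_i$ is still $F_i$, and $V_i$ is still an independent uniform variable. So $U_i$ is uniform. Applying this to any finite set of indices, in the order given by $t$, proves the independence. For the last statement, (S1) gives $U\preceq(E,\zeta,t,V)$. Conversely, (S2) recovers $\zeta$, then (S1) recovers $F_i$, and we can solve for $V_i$.
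\end{proof}

\section{Switch Preliminaries}\label{switches}

From now until the end of Section \ref{induction}, $X$ is a finite field that has a switch and is a finitary factor of a noise. In particular, $X$ is mixing.

\subsection{Markers}

\begin{lemma}\label{markers}
There are finite fields $C$ and $Z$ with $X\approx(C,Z)$, and a $C$-local set $S$ with $0<\rho(S)<1$, such that $Z$ has values in $\{0,1\}$, vanishes off $S$, and satisfies
\[\PP\big(Z_0=1\mid C,(Z_u)_{u\ne0}\big)=p(C,Z)\quad\text{on }\{0\in S\}.\]
Here $p$ is continuous, $\max(p,1-p)\le2^{-\kappa}$ for a constant $\kappa\in(0,1]$, and
\[|p(c,z)-p(c,z')|\le\sum_{u:\,z_u\ne z'_u}\alpha_u,\qquad\alpha_u\ge0,\quad\alpha_0=0,\quad\sum_u\alpha_u\le\frac1{10}.\]
\end{lemma}

\begin{proof}
Let $\Delta\subset\Lambda_s$, $a$, $b$, $\Psi$ and $\theta$ be as in Definition \ref{switch}.

We claim that there are $s_1$ and $c_1>0$ with the following property. For every $g\ne0$, some event of probability at least $c_1$, depending on the noise in $\Lambda_{s_1}\cup(g+\Lambda_{s_1})$, forces $X_0\ne X_g$. Indeed, $X$ is nonconstant, so two different values of $X_0$ are forced by events of positive probability that depend on finitely many noise coordinates. Independence then handles all large $g$. For each of the finitely many other $g$, mixing gives $\PP(X_0\ne X_g)>0$, and some event of the same kind forces $X_0\ne X_g$.

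Let $r$ be large. For $0<|g|\le r+s$, the set $O_g=\{v:v,\,v+g\in\Lambda_r\setminus\Delta\}$ has at least $(r-s)^d-2|\Delta|$ points. Among them we can choose at least $|O_g|/(3|\Lambda_{2s_1}|)$ points whose translates of $\Lambda_{s_1}\cup(g+\Lambda_{s_1})$ are disjoint. Hence, with $c_2>0$ independent of $r$ and $g$,
\[\PP(X_v=X_{v+g}\text{ for all }v\in O_g)\le e^{-c_2r^d}.\]
The sum over $g$ tends to zero. So for every large $r$ there is a pattern $w$ on $\Lambda_r$, of positive probability, that extends $a$ and has none of these periodicities. Let $w'$ be $w$ with $a$ replaced by $b$.

For any configuration $x$, let $S(x)$ be the set of $u$ such that $\tau_ux$ shows $w$ or $w'$ on $\Lambda_r$. By the choice of $w$, distinct points of $S(x)$ are more than $r+s$ apart. Exchanging $a$ and $b$ at a point of $S(x)$ therefore destroys no other occurrence. The reverse exchange destroys none either, so the exchange leaves $S(x)$ unchanged.

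Let $C$ be $X$ with every occurrence of $w'$ changed to $w$, and let $Z$ be the indicator of the occurrences of $w'$ in $X$. Then $S=S(X)=S(C)$ and $X\approx(C,Z)$. Write $x(c,z)$ for the configuration obtained from $c$ by writing $b$ on $u+\Delta$ for each $u\in S(c)$ with $z_u=1$. If $0\in S(c)$, let $p(c,z)=e^\Psi/(1+e^\Psi)$, with $\Psi$ evaluated at $x(c,z)$ off $\Delta$. Otherwise let $p=1/2$.

On $\{0\in S\}$, the variables $X_{\Delta^c}$ and $(C,(Z_u)_{u\ne0})$ determine each other. This gives the formula for the conditional probability. Since $\Psi$ is bounded and continuous, $p$ is continuous and $\kappa$ exists. Finally, we may take $\alpha_u=\sum_{v\in(u+\Delta)\setminus\Lambda_r}\theta_v$. The sum of these numbers is at most $|\Delta|\sum_{|v|>r}\theta_v$, which is less than $1/10$ for large $r$.
\end{proof}

\subsection{Hiding Switches}

For a $C$-local set $R\subset S$, define
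\[A^R=(C,\ 1_R,\ Z\cdot1_{R^c}).\]
This is $X$ with the switches in $R$ hidden. Note that $A^\emptyset\approx X$, and that $A^R$ is $A^{R'}$-local when $R'\subset R$. The field $C$ is nonconstant and mixing, so its law has no atoms.

\begin{lemma}\label{deficit}
We have $\kappa\rho(R)\le h(X)-h(A^R)\le\rho(R)$.
\end{lemma}

\begin{proof}
The middle term is $h(Z\mid A^R)$. By the chain rule, it lies between $H(Z_0\mid A^R,(Z_u)_{u\ne0})$ and $H(Z_0\mid A^R_0)$. The first of these is at least $\kappa\rho(R)$ by Lemma \ref{markers}, and the second is at most $\rho(R)$.
\end{proof}

\subsection{Conditional Laws}

Let $\Gamma=\sum_{k\ge0}\alpha^{*k}$ be the sum of the convolution powers of $\alpha$. Then $\Gamma$ is summable and $\sum_{u\ne0}\Gamma_u\le1/9$.

We use Dobrushin's comparison theorem in the following form; see \cite{Fo} and \cite[Theorem 8.20]{Ge}. Let $\pi$ and $\pi'$ be probability measures on $\{0,1\}^{\z^d}$. Suppose that their conditional probabilities of a $1$ at $v$, given all other sites, are functions $\gamma_v$ and $\gamma'_v$, each of which varies by at most $\sum_{u:\,z_u\ne z'_u}\alpha_{u-v}$ between configurations $z$ and $z'$. Then, for every event $D$ depending on a finite set $T$ of sites,
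\begin{equation}\label{dob}
|\pi(D)-\pi'(D)|\le\sum_{v\in T}\sum_u\Gamma_{u-v}\,b_u,\qquad b_u=\sup_z|\gamma_u(z)-\gamma'_u(z)|\le1.
\end{equation}

Let $t$ be independent of $X$, and let $P\supset S^c$ be a set determined by $(C,t)$. We call its sites {\em pinned}. Almost surely, the conditional law of $Z$ given $(C,t,Z_P)$ is a measure of the above kind. Its function $\gamma_v$ is the constant $Z_v$ if $v$ is pinned, and is $p(\tau_vC,\tau_v\,\cdot)$ otherwise. So (\ref{dob}) compares the conditional laws at any two outcomes in a fixed set of full measure. In the next section all outcomes are taken from such a set, on which the times are also distinct and the formulas of Section \ref{sampling} hold. Primes refer to the second outcome.

\section{Storing Bits in Switches}\label{storing}

For a cube $T=[0,n)^d\cap\z^d$, put $\Gamma^T_g=\sum_{v\in T}\sum_{u\in g+T}\Gamma_{u-v}$. Call $L$ a {\em safe distance} for $T$ if
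\begin{equation}\label{safe}
\sum_{|g|\ge L}\Gamma^T_g\le2^{-|T|-2}.
\end{equation}
Every cube has a safe distance, and $L=1$ is safe for $T=\{0\}$.

\subsection{One Round}

Let $K\subset S$ and $Q\subset S$ be $C$-local. Let $\mathcal T$ be a $C$-local set of corners whose tiles $g+T$ are disjoint and satisfy $K\cap(g+T)\subset Q$. Assume that distinct corners are at least a safe distance $L$ apart.

For $g\in\mathcal T$, let $\zeta_g\in\{0,1\}^T$ be the pattern of $Z\cdot1_K$ on $g+T$. For other $g$, let $\zeta_g$ be the zero pattern. Order $\{0,1\}^T$ arbitrarily, and apply Section \ref{sampling} with $E=A^Q$. Conditioning on $\mathcal F_g$ pins the sites outside $Q$, together with the sites of $K$ in the tiles of the corners that precede $g$.

\begin{lemma}\label{round}
In this setting {\rm(S1)} and {\rm(S2)} hold. Moreover, fix an outcome in which $g$ is a corner, and let $k=|K\cap(g+T)|$. If a second outcome has $\zeta'_g=\zeta_g$ and has $E'$ close enough to $E$, then
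\begin{equation}\label{close}
|U_g-U'_g|\le2^{1-\kappa k}.
\end{equation}
\end{lemma}

\begin{proof}
We estimate $F_g-F'_g$ by (\ref{dob}). If $(E',\zeta',t')\to(E,\zeta,t)$, then $b_u\to0$ for each $u$. Dominated convergence gives (S1).

Now suppose only that $E'\to E$. Then $b_u\to0$ except at sites in the other tiles, and those sites contribute at most $2^{-|T|-2}$ by (\ref{safe}). So eventually $|F_g-F'_g|\le2^{-|T|-1}$. By Lemma \ref{markers}, the interval $[F_g(\zeta_g-),F_g(\zeta_g)]$ has length at most $2^{-\kappa k}$. Since $\kappa k\le|T|$, this proves (\ref{close}).

To prove (S2), fix $\eta>0$ and a box $\Lambda_\ell$. Call every corner outside $\Lambda_\ell$ {\em doubtful}. Go through the corners $g\in\Lambda_\ell$ in the order given by $t$, and put
\[\delta_g=\eta+\sum_{f}\Gamma^T_{f-g},\]
where $f$ ranges over the doubtful corners that lie outside $\Lambda_\ell$ or precede $g$. Call $g$ doubtful if $|U_g-F_g(a)|\le\delta_g$ for some symbol $a$.

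Both $F_g$ and $\delta_g$ are determined by $\mathcal F_g$ and the preceding values of $U$. So by Lemma \ref{seq}, the probability $x_g$ that $g$ is a doubtful corner satisfies
\[x_g\le2^{|T|+1}\Big(\eta+\sum_{|f-g|\ge L}\Gamma^T_{f-g}\,x_f\Big)\qquad(g\in\Lambda_\ell).\]
Let $\bar x=\sup_g\limsup_{\ell\to\infty}x_g$. By (\ref{safe}), $\bar x\le2^{|T|+1}\eta+\bar x/2$, so $\bar x\le2^{|T|+2}\eta$.

Fix $\ell$ and an outcome. We claim that if $(E',t',U')$ is close enough to $(E,t,U)$, then $\zeta'_g=\zeta_g$ at every corner $g\in\Lambda_\ell$ that is not doubtful for the fixed outcome. Choose a finite set $W$ such that, for each $g\in\Lambda_\ell$, the sites outside $W$ contribute less than $\eta/3$ to the bound (\ref{dob}) for $F_g-F'_g$. When the two outcomes are close enough, the following hold for all corners $g\in\Lambda_\ell$:
\begin{itemize}
\item the corners in $\Lambda_\ell$ and the corners whose tiles meet $W$ are the same in both outcomes, and come in the same order;
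\item the two outcomes have the same $E$ and the same $K$ on $W$;
\item the unpinned sites in $W$ contribute less than $\eta/3$;
\item $|U_g-U'_g|<\eta/3$.
\end{itemize}
Argue by induction along the order. A pinned site $u\in W$ has $b_u=0$ unless it lies in the tile of a doubtful corner preceding $g$. Hence $|U_g-U'_g|+|F_g(a)-F'_g(a)|<\delta_g$ for every $a$. If $g$ is not doubtful, then $U_g$ and $U'_g$ lie on the same side of each corresponding threshold, so $\zeta'_g=\zeta_g$. This proves the claim.

It follows that $\mathsf u(\zeta_0\mid E,t,U)\le x_0$. Letting $\ell\to\infty$ and then $\eta\to0$ proves (S2).
\end{proof}

\subsection{Several Rounds}

\begin{proposition}\label{store}
Let $R'\subset R\subset S$ be $C$-local. Let $m$ be a $C$-local field of nonnegative integers such that either $m=0$ or $\EE m_0<\kappa\rho(R\setminus R')$. Let $V$ be a noise independent of $X$. For every $\varepsilon>0$ there is an $m$-string $\beta$ over $A^R$ such that $(A^{R'},V)$ is free over $(A^R,\beta)$ and
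\[\mathsf u(\beta_0\mid A^{R'})<\varepsilon.\]
\end{proposition}

\begin{proof}
Put $K=R\setminus R'$. If $m\ne0$, choose $\gamma>0$ with $\EE m_0+2\gamma<\kappa\rho(K)$. Choose a cube $T$ so large that $2^{2-\gamma|T|}<\varepsilon/2$ and that the event
\begin{equation}\label{room}
\sum_{v\in T}m_v\le\kappa|K\cap T|-\gamma|T|
\end{equation}
has probability greater than $1-\varepsilon/4$. Apply Lemma \ref{packing} to $C$, with this event and a safe distance for $T$, to obtain $\mathcal T_1,\dots,\mathcal T_J$. If $m=0$, take $J=0$.

We reveal the switches in $K$ in $J+1$ rounds. Round $j\le J$ reveals those in the tiles of $\mathcal T_j$. The last round reveals the remaining ones, using one-point tiles and $L=1$. Let $Q_j$ be the set that is still hidden after round $j$, so that $Q_0=R$ and $Q_{J+1}=R'$. Split $V$ into independent noises $t^j$ and $V^j$. By Lemmas \ref{seq} and \ref{round},
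\[(A^{Q_j},t^j,V^j)\approx(A^{Q_{j-1}},t^j,U^j).\]
The pair $(t^j,U^j)$ consists of two independent noises. It is independent of the tuple formed by $A^{Q_{j-1}}$ and the pairs $(t^i,V^i)$ with $i<j$. That tuple determines $A^R$ and the earlier pairs $(t^i,U^i)$. Consequently
\[(A^{R'},V)\approx\big(A^R,(t^j,U^j)_{j\le J+1}\big),\]
and the noises on the right are independent of each other and of $A^R$.

For $g\in\mathcal T_j$, remove the first $\ell=\sum_{v\in g+T}m_v$ digits of $U^j_g$, and distribute them over the tile as the words $\beta_v$. For $v$ outside these tiles, remove the first $m_v$ digits of $t^1_v$ and use them as $\beta_v$. The number of digits removed at each site is $C$-local. So $\beta$ is an $m$-string over $A^R$, and the remaining digits form an independent noise. This proves freeness.

If $m=0$, there is nothing more to prove. Otherwise, consider a corner $g\in\mathcal T_j$. The fields $E$ and $\zeta$ of round $j$ are $A^{R'}$-local. By (\ref{close}), the first $\ell$ digits of $U^j_g$ are constant on a neighborhood of the given value of $A^{R'}$, unless $U^j_g$ is within $2^{1-\kappa k}$ of a multiple of $2^{-\ell}$. By (\ref{room}), the conditional probability of this exception given $C$ is at most
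\[2^{\ell+2-\kappa k}\le2^{2-\gamma|T|}<\varepsilon/2.\]
The origin lies outside the tiles with probability less than $\varepsilon/2$, and the estimate follows.
\end{proof}

\section{Bernoulli Shift Preliminaries}\label{bernoulli}

By Lemma \ref{deficit}, $h(X)\ge\kappa\rho(S)>0$. For a large integer $N$, let $\lambda$ be the least positive solution of
\[H(\lambda)+N\lambda=h(X).\]
Since $\lambda\le h(X)/N$, every sufficiently large $N$ satisfies
\begin{equation}\label{lambda}
H(\lambda)<\kappa\rho(S).
\end{equation}
Fix such an $N$. Let $M$ be an i.i.d.\ field of zeros and ones with mean $\lambda$. Let $Y_v$ consist of $M_v$ and a word of $NM_v$ independent fair bits. Then $Y$ is a finite i.i.d.\ field with $h(Y)=h(X)$.

For an $M$-local integer field $n$ with $0\le n\le NM$, let $B^n_v$ consist of $M_v$ and the first $n_v$ bits at $v$. Then
\begin{equation}\label{ydeficit}
h(X)-h(B^n)=\EE(NM_0-n_0).
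\end{equation}
If $m\ge0$ is $M$-local and $n+m\le NM$, then appending an $m$-string to $B^n$ gives a copy of $B^{n+m}$. The possible values of $\EE m_0$ are dense in $[0,h(X)-h(B^n)]$. To see this, multiply $NM_0-n_0$ by indicators of finite unions of cylinders, and use the fact that the law of $M$ has no atoms.

\section{The Stages of the Induction}\label{induction}

Assume now that $X$ satisfies condition (ii) of Theorem \ref{main}, and let $\Omega=(X,V)$. Every field constructed in this section is a factor of this one field $\Omega$, and hence is mixing.

\begin{definition}
A {\em stage} is a pair of fields $(A,B)$, distributed as $A^R$ and $B^n$ for some $R$ and $n$, such that $\Omega$ is free over $A$, $\Omega$ is free over $B$, and
\[h(B\mid A)<\kappa\rho(R),\qquad h(B)<h(X).\]
\end{definition}

\subsection{The First Stage}

By Proposition \ref{store}, with $R=S$, $R'=\emptyset$ and $m=0$, the field $\Omega$ is free over $A^S$. Since $\Omega$ is $\approx$ a noise, Lemma \ref{absorb} shows that it is also free over a copy of $B^0=M$. These two fields form a stage, by (\ref{lambda}).

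\subsection{From One Stage to the Next}

\begin{proposition}\label{step}
Let $(A,B)$ be a stage with data $R$ and $n$, and let $\varepsilon>0$. There is a stage $(A',B')$ with data $R'\subset R$ and $n'\ge n$ such that:
\begin{enumerate}
\item $A$ is obtained from $A'$ by hiding the switches in $R$, and $B$ is obtained from $B'$ by keeping the first $n_v$ bits at each site $v$;
\item $\rho(R')<\varepsilon$ and $h(X)-h(B')<\varepsilon$;
\item $\mathsf u(B_0\mid A')<\varepsilon$ and $\mathsf u(A'_0\mid B')<\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since the law of $C$ has no atoms, we can choose a $C$-local set $R'\subset R$ and a $C$-local field $m$ of zeros and ones with
\[0<\rho(R')<\varepsilon,\qquad h(B\mid A)<\EE m_0<\kappa\rho(R\setminus R').\]
Put $\sigma=\kappa\rho(R')/4$.

We first enlarge $A$. Let $\delta>0$. Proposition \ref{coding}, applied with $Z=B$, gives an $m$-string $\beta$ over $A$ and an independent noise $V'$ such that $\Omega\approx(A,\beta,V')$ and $\mathsf u(B_0\mid A,\beta)<\delta$. Choose $r$ so that, with probability greater than $1-\delta$, the pattern of $(A,\beta)$ on $\Lambda_r$ a.s.\ determines $B_0$.

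Apply Proposition \ref{store} with error $\delta/|\Lambda_r|$. It gives a finitary isomorphism from a triple with the law of $(A,\beta,V')$ to the product of $A^{R'}$ and a noise. Apply this isomorphism to $(A,\beta,V')$ itself, and let $A'$ be the first component of the result. Then $A'$ is distributed as $A^{R'}$, the field $\Omega$ is free over $A'$, and hiding $R$ in $A'$ gives $A$. Also $\mathsf u(\beta_{\Lambda_r}\mid A')<\delta$, and so $\mathsf u(B_0\mid A')<2\delta$. By Lemma \ref{basic}(d), we can choose $\delta$ so small that
\[\mathsf u(B_0\mid A')<\varepsilon,\qquad h(B\mid A')<\sigma.\]

We next enlarge $B$. Lemma \ref{deficit} gives $h(A')\le h(X)-4\sigma$. Therefore
\[h(A'\mid B)=h(A')+h(B\mid A')-h(B)<h(X)-h(B)-3\sigma.\]
By Section \ref{bernoulli}, there is an $M$-local field $m'\ge0$ with $n'=n+m'\le NM$ and
\[h(A'\mid B)<\EE m'_0<h(A'\mid B)+\sigma.\]
Apply Proposition \ref{coding} over $B$, with $Z=A'$, and append the resulting $m'$-string to $B$. This gives a copy $B'$ of $B^{n'}$ over which $\Omega$ is free. Taking the error small enough, we have
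\[\mathsf u(A'_0\mid B')<\varepsilon,\qquad h(A'\mid B')<\sigma.\]

Since $h(B')=h(B)+\EE m'_0$, the choice of $m'$ gives
\[h(A')<h(B')<h(A')+2\sigma.\]
By Lemma \ref{deficit}, it follows that $h(X)-\varepsilon<h(B')<h(X)$. Finally,
\[h(B'\mid A')=h(B')-h(A')+h(A'\mid B')<3\sigma<\kappa\rho(R').\]
So $(A',B')$ is a stage with the required properties.
\end{proof}

\section{Convergence of the Stages}\label{convergence}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{absorb} shows that (i) implies (ii), and (ii) clearly implies (iii).

To see that (iii) implies (ii), we use Eilenberg's swindle. Take independent copies $X^0,X^1,\dots$ of $X$ and $X'^1,X'^2,\dots$ of $X'$. Grouping them as $X^0$ and the pairs $(X^j,X'^j)$, $j\ge1$, shows that the whole family is $\approx$ the product of $X$ and a noise. Grouping them as the pairs $(X^j,X'^{j+1})$, $j\ge0$, shows that it is $\approx$ a noise.

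Assume (ii). Starting from the first stage, apply Proposition \ref{step} repeatedly, with $\varepsilon=2^{-k}$ at the $k$th step. This gives stages $(A_k,B_k)$ with data $R_k$ and $n_k$, all on the probability space of $\Omega$.

The sets $R_k$ decrease, and their densities tend to zero. So each coordinate of $A_k$ is a.s.\ eventually constant, and the limit $X^*$ is distributed as $A^\emptyset$. By (\ref{ydeficit}), the fields $B_k$ converge in the same way to a field $Y^*$ distributed as $Y$. Each $A_k$ is $X^*$-local, and each $B_k$ is $Y^*$-local.

The symbol $(A_k)_0$ shows whether $0\in R_k$, and it equals $X^*_0$ if $0\notin R_k$. By Lemma \ref{basic}(b),
\[\mathsf u(X^*_0\mid Y^*)\le \mathsf u\big((A_k)_0\mid B_k\big)+\rho(R_k)<2^{1-k}.\]
Likewise, $(B_k)_0$ shows whether it contains all $NM_0$ bits. Hence
\[\mathsf u(Y^*_0\mid X^*)\le \mathsf u\big((B_k)_0\mid A_{k+1}\big)+h(X)-h(B_k)<2^{1-k}.\]
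Letting $k\to\infty$ and using Lemma \ref{basic}(a), we obtain $X^*\approx Y^*$. Since $A^\emptyset\approx X$, the field $X$ is finitarily isomorphic to $Y$. This proves (i).

The field $Y$ depends only on $h(X)$ and $N$, and any sufficiently large $N$ is allowed. Two fields of equal entropy can therefore be given the same $Y$, which proves the last assertion.
\end{proof}

\begin{corollary}\label{stable}
Let $X$ be a finite field that satisfies {\rm(iii)}, with or without a switch. Then $X\times W$ is finitarily Bernoulli for every nonconstant finite i.i.d.\ field $W$.
\end{corollary}

\begin{proof}
The product satisfies (iii) by Lemma \ref{absorb}. Changing $W_0$ gives a switch with constant $\Psi$.
\end{proof}

\section{Finitary Isomorphism for the Models}\label{examples}

A nonconstant finite i.i.d.\ field has a switch and satisfies (i). So Theorem \ref{models} follows from Theorem \ref{main} once we find a switch and verify (ii) for each model.

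For (a), (b) and (c) we use Lemma \ref{seq}, with $E$ trivial and $\zeta=X$. Its conclusion $(X,t,V)\approx(t,U)$ is exactly (ii). Write the two symbols as $1$ and $0$, and list $1$ first when forming $F_i$. With $p_i=\PP(X_i=1\mid\mathcal F_i)$, we then have $X_i=1$ if and only if $U_i<p_i$.

\subsection{The Uniform Spanning Forest}

The forest is the weak limit of the uniform spanning trees of growing boxes \cite{Pe}. We use two classical facts \cite[Chapters 2 and 4]{LP}. By Kirchhoff's theorem, the probability that an edge belongs to the uniform spanning tree of a finite graph is the effective resistance between its endpoints. By Rayleigh's principle, deleting edges can only raise this resistance, and identifying vertices can only lower it.

In particular, the resistances of all edges of a finite graph add up to its {\em rank}, the number of vertices minus the number of components. Identifying two vertices lowers the rank by at most one.

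\begin{proof}[Proof of Theorem \ref{models}(a)]
The origin is a leaf with positive probability. Indeed, $\Lambda_1\setminus\{0\}$ is connected, so any spanning tree of a large box can be altered inside $\Lambda_1$ to make the origin a leaf, and this map is boundedly many-to-one. Attaching the leaf to a different neighbor is a bijection between sets of spanning trees. This gives a switch with $\Psi=0$.

Fix a box with $s$ edges and $b$ boundary vertices, and go through its edges in the order given by $t$. We label each edge present, absent or doubtful. At any step, form two graphs on the unlabeled edges of the box. In both, the present edges are contracted and the absent edges are deleted. In $G^+$ the doubtful edges are deleted. In $G^-$ they are contracted, and all boundary vertices are identified. Let $p_e^\pm$ be the resistance of the next edge $e$ in $G^\pm$. Label $e$ present if $U_e<p_e^-$, absent if $U_e>p_e^+$, and doubtful otherwise.

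Suppose that the earlier labels ``present'' and ``absent'' agree with $X$. Conditioning a uniform spanning tree on finitely many edges amounts to contracting or deleting them. So Rayleigh's principle places the probability of $e$ in $[p_e^-,p_e^+]$, given the preceding edges of the box and any finite set of edges outside it. This remains true in the weak limit, and martingale convergence gives $p_e^-\le p_e\le p_e^+$. By induction, every label other than ``doubtful'' agrees with $X$. The labels are $\preceq(t,U)$.

Let $D_j$ be the number of doubtful edges after $j$ steps. Then $G^-$ is obtained from $G^+$ by at most $D_j+b$ identifications, so their ranks differ by at most $D_j+b$. The next edge is uniform among the $s-j$ unlabeled edges, and its value of $U$ is an independent uniform variable. Hence
\[\EE(D_{j+1}+b)\le\Big(1+\frac1{s-j}\Big)\EE(D_j+b),\qquad\text{so}\qquad\EE D_{s-k}\le\frac{b(s+1)}{k+1}.\]
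As the box grows, $b/s\to0$. Taking $k=\lceil\sqrt{bs}\,\rceil$ gives $\EE D_s\le k+\EE D_{s-k}=o(s)$. Now $\mathsf u(X_e\mid t,U)$ depends only on the direction of $e$, and it is at most the probability that $e$ is doubtful. So it is zero, which is (S2).

For (S1), form $G^\pm$ using the true states of the preceding edges, with no doubtful edges. This gives bounds $f_e^-\le p_e\le f_e^+$ with $f_e^\pm\preceq(X,t)$. The ranks now differ by at most $b$, so
\[\sum_e\EE(f_e^+-f_e^-)\le\sum_{j<s}\frac b{s-j}=O(b\log s)=o(s).\]
By stationarity and Lemma \ref{basic}(c), $p_e\preceq(X,t)$.
\end{proof}

\subsection{Monotone Models}

\begin{proof}[Proof of Theorem \ref{models}(b) and (c)]
In the random-cluster model, suppose that all edges at the origin except one are closed. The odds that this edge is open are then $p/(q(1-p))$, whatever the rest of the configuration. In the Ising model, the log-odds of the spin at the origin are an affine function of the other spins, with summable coefficients. So both models have switches.

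Let $\Lambda$ be the set of edges, or of sites, of a box. Let $\mu^+$ and $\mu^-$ be the wired and free, or the plus and minus, measures on $\{0,1\}^\Lambda$. For $i\in\Lambda$ and $K\subset\Lambda\setminus\{i\}$, let $\mu^\pm(i\mid x_K)$ be the conditional probability of a $1$ at $i$. By the FKG lattice condition \cite[Chapters 2--4]{Gr}, both functions increase with $x_K$, and
\[\mu^-(i\mid X_K)\le\PP(X_i=1\mid X_K,X_{\Lambda^c})\le\mu^+(i\mid X_K)\quad\text{a.s.}\]
Taking $K=K(i)$ to be the set of indices in $\Lambda$ that precede $i$, we obtain the same bounds for $p_i$.

Define $X^\pm$ on $\Lambda$ recursively, by setting $X_i^\pm=1$ if and only if $U_i<\mu^\pm(i\mid X^\pm_{K(i)})$. Then $X^\pm$ has law $\mu^\pm$, and $X^\pm\preceq(t,U)$. By induction, $X^-\le X\le X^+$ on $\Lambda$. It follows that both
\[\mathsf u(X_i\mid t,U)\qquad\text{and}\qquad\EE\big[\mu^+(i\mid X_{K(i)})-\mu^-(i\mid X_{K(i)})\big]\]
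are at most $\mu^+(x_i=1)-\mu^-(x_i=1)$. By uniqueness, this difference tends to zero as the box grows. Lemma \ref{basic} now gives (S2) and (S1).
\end{proof}

\subsection{The Potts Gradient}

We use the Edwards--Sokal coupling \cite[Section 4.6]{Gr}. Let $\omega$ have the random-cluster law, with $0<p<1$ and integer $q\ge2$. Under the hypotheses of (d), it has exactly one infinite cluster \cite[Chapter 4]{Gr}. Give that cluster the color $0$, and give the finite clusters independent uniform colors in $\z/q\z$. The resulting coloring $\sigma$ has the Potts law. Its gradient $X$ assigns to each forward edge from $u$ to $v$ the difference $\sigma_v-\sigma_u$. Given $\sigma$, the edges with $X_e=0$ are open in $\omega$ independently with probability $p$, and all other edges are closed.

\begin{proof}[Proof of Theorem \ref{models}(d)]
Suppose that the origin has the same color as all its neighbors. Adding $1$ to $\sigma_0$ then multiplies probabilities by $(1-p)^{2d}$ and changes $X$ only at the edges of the origin. This gives a switch.

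By Lemma \ref{absorb}, $(X,\omega,V)$ is free over $X$. By part (b), it is therefore enough to show that it is also free over $\omega$.

Choose $f(s)\ge4s$ so large that, with probability at least $1-2^{-s}$, the box $\Lambda_{7s}$ meets no finite cluster with $f(s)$ or more vertices. The {\em root} $r(K)$ of a finite cluster $K$ is its lexicographically least vertex. Let $v(K)$ be the vertex nearest to $r(K)$ among those whose cluster has at least $f(|K|)$ vertices, with ties broken lexicographically. The cluster of $v(K)$ is the {\em parent} of $K$. By stationarity, the infinite cluster has no least vertex. Hence the set of roots, and the vertex $v(K)$ attached to each root, are finitary functions of $\omega$.

Almost surely, every chain of parents reaches the infinite cluster. For suppose that $K_0,K_1,\dots$ is an infinite chain of finite clusters, with sizes $s_j$. Let $o$ be a vertex of the infinite cluster, and put $d_j=|r(K_j)-o|$. Then
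\[|v(K_j)-o|\le2d_j,\qquad d_{j+1}\le2d_j+s_{j+1},\qquad s_{j+1}\ge4s_j.\]
So for large $j$ we have $d_j\le3s_j$ and $v(K_j)\in\Lambda_{7s_j}$. By the choice of $f$ and the Borel--Cantelli lemma, this has probability zero.

Put $\xi_{r(K)}=\sigma_{r(K)}-\sigma_{v(K)}$ at each root, and $\xi_v=0$ elsewhere. Summing $X$ along a path shows that $\xi\preceq(X,\omega)$. Given $\omega$, the labels at the roots are independent and uniform, as one sees by listing any finite family of clusters in order of decreasing size.

Conversely, follow the chains of parents from the two endpoints of an edge. After finitely many steps they arrive at vertices joined by a finite open path. The two chains, their labels and this path determine the value of $X$ on the edge. Thus $(X,\omega)\approx(\omega,\xi)$. By Lemma \ref{absorb}, $(X,\omega,V)$ is free over $\omega$.
\end{proof}

\end{document}
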